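\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath,amsfonts}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\nr}{{\rm nr}}

\title{Zero-cycles, Pfister forms and universal unramified cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension at least $2$ in characteristic $0$. We prove that a $0$-cycle on $X$ pairs nontrivially with a mod $2$ unramified class defined over some extension of the base field, unless it is, modulo $2$, the ramification cycle of a $1$-cycle on the Hilbert square of $X$. It follows that the Artin--Mumford and Benoist--Ottem obstructions on a singular fibre produce unramified classes on the very general fibre. This applies to the very general quartic fourfold. The main step says that the norm group modulo squares of any geometrically integral projective variety is cut out by Pfister forms.
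\end{abstract}

\section{Introduction}

All fields have characteristic $0$, and $H^n(F)$ denotes the Galois cohomology of a field $F$ with coefficients in $\Z/2$. Let $X$ be a smooth projective geometrically connected variety over a field $k$. Its unramified cohomology $H^n_\nr(X)\subset H^n(k(X))$ consists of the classes with zero residue along every prime divisor. For a field extension $L/k$, evaluation at closed points followed by corestriction gives a pairing
\begin{equation}\label{eqpairing}
H^n_\nr(X_L)\times \CH_0(X)\rightarrow H^n(L),\qquad (\alpha,z)\mapsto \alpha(z).
\end{equation}
Following \cite{ACP}, we say that the unramified cohomology of $X$ is {\it universally trivial} if $H^n(L)\rightarrow H^n_\nr(X_L)$ is surjective for all $n$ and all finitely generated $L/k$.

Over $\C$, this holds when $X$ has a Chow decomposition of the diagonal, for instance when $X$ is stably rational. Such a decomposition also kills the Artin--Mumford invariant ${\rm Tors}\,H^3(X,\Z)$ and the quotients $H^j(X,\Z)/\widetilde{N}^1H^j(X,\Z)$, $j>0$, by the classes of strong coniveau $1$ (see \cite{BeOt}, \cite{Vconiveau}). For rationally connected threefolds the last invariant vanishes in degree $3$, by Voisin \cite{Vconiveau} modulo torsion and by Tian \cite{Tian} in general. It can be nonzero in higher dimension \cite{OtRe}. One would like to know whether unramified cohomology, taken over all fields, accounts for every obstruction to a decomposition of the diagonal. This is true if much more general coefficients are allowed.

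\begin{theo} (Merkurjev, \cite{Merk}) The group $\CH_0(X)$ is universally trivial if and only if $M(k)=M_\nr(X)$ for every cycle module $M$.
\end{theo}

The cycle module used in the proof is built from the $0$-cycles of $X$ itself, so the theorem produces no class in Galois cohomology. For cubic hypersurfaces, the universal triviality of $\CH_0$ and that of unramified cohomology are listed as two separate open questions in \cite{ACP}. Kahn \cite{Kahn} relates the two properties for surfaces. Voisin \cite{Vinvent} finds a nonconstant class of degree $3$ on the very general quartic double solid with seven nodes, using its intermediate Jacobian. These arguments are specific to low dimension.

We give a construction of unramified classes which works in every dimension. Let $X^{[2]}$ be the Hilbert square, let $i:E\hookrightarrow X^{[2]}$ be the divisor of nonreduced subschemes, and let $p_E:E\rightarrow X$ be the projection. Put
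$$\rho:=p_{E*}\circ i^*:\CH_1(X^{[2]})\rightarrow \CH_0(X).$$
A curve in $X^{[2]}$ comes with a double cover mapping to $X$, and $\rho$ gives the image of the ramification divisor of this cover. Our main result is the following.

\begin{theo}\label{theomain}
Assume ${\rm dim}\,X\geq2$, and let $z\in\CH_0(X)$ be a class which does not belong to $2\CH_0(X)+{\rm Im}\,\rho$. Then there exist a finitely generated extension $L/k$, an integer $n$ and a symbol $\alpha\in H^n_\nr(X_L)$ such that $\alpha(z)\neq0$.
\end{theo}

\begin{coro}\label{corodiag}
Assume that $k$ is algebraically closed, that $m={\rm dim}\,X\geq 2$, and that the unramified cohomology of $X$ is universally trivial. Then for $x\in X(k)$,
\begin{equation}\label{eqdiag}
\Delta_X=X\times x+Z+2Z'+\rho(\Gamma)\ \ {\rm in}\ \CH_m(X\times X),
\end{equation}
where $Z$ is supported on $D\times X$ for a divisor $D\subset X$, $\Gamma\in\CH_{m+1}(X\times X^{[2]})$, and $\rho$ acts on the second factor.
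\end{coro}

\begin{proof}
Let $\delta\in X(k(X))$ be the generic point. Constant classes vanish on the degree $0$ cycle $\delta-x$. Apply Theorem \ref{theomain} to this cycle on $X_{k(X)}$ and take closures in $X\times X$.
\end{proof}

This falls short of the full converse: we treat only the prime $2$, and we do not know how to remove the term $\rho(\Gamma)$. However, this term acts trivially on the classes used by Artin--Mumford and by Benoist--Ottem, and (\ref{eqdiag}) specializes. We thus get the following result, where a bar denotes reduction modulo $2$.

\begin{theo}\label{theospec}
Let $\mathcal{X}\rightarrow B$ be a flat projective morphism of integral complex varieties whose general fibre is smooth connected of dimension $m\geq3$. Let $U$ be the smooth locus of an integral fibre. Let $Y$ be a smooth projective compactification of $U$ whose boundary is a union of smooth divisors $Y_j$. Assume that there is a class $\sigma\in H^3(Y,\Z)$ satisfying one of the following conditions.

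(a) $2\sigma=0$, $\overline{\sigma}\neq0$, and $\overline{\sigma}$ vanishes on each $Y_j$.

(b) $\overline{\sigma}^2\neq0$, and $\overline{\sigma}^2$ vanishes on each $Y_j$.

\noindent Then the unramified cohomology of the very general fibre is not universally trivial.
\end{theo}

The degeneration method of \cite{Vinvent}, \cite{CTP}, \cite{Schr} concludes from such data that the very general fibre has no decomposition of the diagonal. The new point is that this fibre carries a cohomological obstruction of its own, although the class $\sigma$ does not deform in general.

\begin{coro}\label{coroex}
Let $X$ be a very general complex quartic fourfold, or a very general hypersurface of bidegree $(2,2)$ in $\PP^2\times\PP^3$. There exists a smooth projective variety $T$ such that $H^*_\nr(T)\rightarrow H^*_\nr(X\times T)$ is not surjective.
\end{coro}

The proof of Theorem \ref{theomain} has two steps. For a variety $D$ over a field $F$, let $N(D)\subset F^*$ be the subgroup generated by the squares and by the norms from the finite extensions of $F$ over which $D$ has a point. In Section \ref{secstep1} we take for $D$ a generic hypersurface $\{f=0\}$ in $X$, and we show that $f(z)\notin N(D)$. The second step, carried out in Section \ref{secstep2}, is the following general statement.

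\begin{theo}\label{theonorm}
Let $D$ be a geometrically integral projective variety over $k$ and let $u\in k^*\setminus N(D)$. There exist a finitely generated extension $L/k$ and a symbol $a\in H^n(L)$ such that
$$a_{L(D)}=0\quad{\rm and}\quad (u)\cup a\neq0\ \ {\rm in}\ H^{n+1}(L).$$
\end{theo}

In other words, some Pfister form over $L$ is split by $D$ and does not represent $u$. When $D$ is a Pfister quadric one can take $L=k$, see \cite{OVV}. The analogue in degree $0$ says that a variety with no point of odd degree splits an anisotropic Pfister form over some extension. It is due to Hoffmann \cite{Hoff} for quadrics and to Vishik \cite{Vishik} in general.

Our argument is different from theirs. We consider the space of maps from $D$ to a large Pfister quadric. It is an intersection of quadrics, and a gap in the motivic cohomology of the Pfister quadric reduces the problem to the individual quadrics containing it. We detect nonvanishing with Milnor operations, an idea taken from \cite{Voe2}, \cite{OVV} and, in the context of coniveau, from \cite{BeOt}. Section \ref{secmaterial} collects the material needed for this. Theorem \ref{theospec} and Corollary \ref{coroex} are proved in Section \ref{seccomments}.

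\section{Quadratic forms and motivic cohomology}\label{secmaterial}

\subsection{The quadratic forms attached to a projective variety}\label{secforms}

Let $D$ be a geometrically integral closed subvariety of a projective space over $k$. Let $S$ be the polynomial ring and let $I\subset S$ be the homogeneous ideal of $D$. We fix $d\geq3$ such that $I_d$ defines $D$ as a scheme, and we put
$$V:=S_d/I_d,\qquad \Lambda:=(S_{2d}/I_{2d})^*.$$
For a field $F\supset k$, each nonzero $\lambda\in\Lambda_F$ gives a nonzero quadratic form $\varphi_\lambda(v)=\lambda(v^2)$ on $V_F$.

\begin{lemm}\label{lelowrank}
(i) If $\varphi_\lambda$ has rank $1$, then $D(F)\neq\emptyset$.

(ii) If $\varphi_\lambda$ has rank $2$, with nondegenerate part $c\langle1,-w\rangle$, then $w\in N(D_F)$.
\end{lemm}

\begin{proof}
Let $\ell\leq 2$ be the rank. We work over $F$. Let $J\supset I$ be the homogeneous ideal with $J_j=\{g\in S_j,\ \lambda(gS_{2d-j})=0\}$, and let $h_j={\rm dim}\,S_j/J_j$. Then $h_j=h_{2d-j}$ and $h_d=\ell$. By Macaulay's theorem \cite[4.2]{BH}, $h_{j+1}\leq h_j$ whenever $h_j\leq j$. Hence $h_j\leq\ell$ for $j\geq d$, and thus for all $j$ by symmetry. The sequence $h_j$ is therefore nonincreasing for $j\geq2$. As $h_{d+1}=h_{d-1}$, we get $h_{d+1}=h_d=\ell$.

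By Gotzmann's persistence theorem \cite[4.3]{BH}, the ideal generated by $J_d$ has codimension $\ell$ in every degree $\geq d$. It defines a subscheme $\xi\subset D_F$ of length $\ell$, and $\lambda$ factors through $H^0(\xi,\mathcal{O}(2d))$. This proves (i). It also proves (ii) if $\xi$ has an $F$-point, since then $N(D_F)=F^*$.

Otherwise $\xi={\rm Spec}\,F'$ with $F'=F(\sqrt{e})$, and the nondegenerate part of $\varphi_\lambda$ is $x\mapsto{\rm Tr}_{F'/F}(\theta x^2)$ for some $\theta\in F'^*$. Its determinant is $eN_{F'/F}(\theta)$ modulo squares. Thus $w=N_{F'/F}(\theta\sqrt{e})$ modulo squares.
\end{proof}

\subsection{The simplicial scheme of a Pfister form}\label{secpfister}

Let $n\geq3$ and put
$$K=k(t_1,\ldots,t_n),\quad a=(t_1,\ldots,t_n)\in H^n(K),\quad \pi=\langle1,-t_1\rangle\otimes\cdots\otimes\langle1,-t_n\rangle,\quad b=2^{n-1}-1.$$
Over an extension of $K$, the symbol $a$ vanishes if and only if $\pi$ is isotropic, or equivalently hyperbolic. Let $\XX$ be the \v{C}ech simplicial scheme of the quadric $\pi=0$. We write $H^{i,j}$ for motivic cohomology with $\Z/2$-coefficients, $\tau\in H^{0,1}$ for the generator, and $Q_r$ for the Milnor operation of bidegree $(2^{r+1}-1,2^r-1)$. These operations are linear over the Milnor $K$-theory of the base field.

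There is a class $\gamma\in H^{n,n-1}(\XX)$ with $\tau\gamma=a$. For $R\subset\{0,\ldots,n-2\}$, let $Q_R$ be the composite of the $Q_r$, $r\in R$, and put
$$\mu:=Q_{n-2}\cdots Q_0\gamma\in H^{2b+1,b}(\XX).$$
We use the following computation of Orlov, Vishik and Voevodsky. See \cite[Section 2]{OVV} and, for the complete statement, \cite[Theorem 5.8]{Yag} or \cite[Section 3]{Vishik}.

\begin{theo}\label{theoovv}
For any field $F\supset K$, the group $\bigoplus_{i>j}H^{i,j}(\XX_F)$ is a free module over $H^*(F)/{\rm Ann}(a)$, where $H^r(F)$ has bidegree $(r,r)$. A basis is given by the classes $\mu^lQ_R\gamma$, for $l\geq0$ and $R\subset\{0,\ldots,n-2\}$.
\end{theo}

The class $\mu^lQ_R\gamma$ has $i-j=l(b+1)+1+\sum_{r\in R}2^r$ and weight $j\geq lb+n-1$. So there is exactly one basis element for each positive value of $i-j$, and we get the gap
\begin{equation}\label{eqgap}
H^{i,j}(\XX_F)=0\quad{\rm if}\ \ i-j>l(b+1)\ \ {\rm and}\ \ j\leq lb+n-2\ \ {\rm for\ some}\ l\geq0.
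\end{equation}
We also get
\begin{equation}\label{eqmu2}
H^{4b+3,2b+1}(\XX_F)=\{(v)\mu^2,\ v\in F^*\},\qquad (v)\mu^2=0\ \Leftrightarrow\ (v)\cup a=0.
\end{equation}
Furthermore,
\begin{equation}\label{eqQmu}
Q_{n-1}\mu=\mu^2.
\end{equation}
Indeed, $\mu^2$ is the only nonzero class in its bidegree, so it suffices to see that $Q_{n-1}\mu\neq0$. On the reduced cohomology of the cone of $\XX\rightarrow{\rm Spec}\,K$, the kernel of $Q_{n-1}$ equals its image (see \cite{Voe2}, \cite{OVV}). A preimage of $\mu$ would have bidegree $(1,0)$, and this reduced cohomology vanishes in that bidegree.

\begin{lemm}\label{lesmooth}
Let $W$ be a smooth connected variety over $F\supset K$ and let $v\in F^*$. If $(v)\cup a=0$ in $H^{n+1}(F(W))$, then $(v)\mu^2=0$ in $H^{4b+3,2b+1}(W\times\XX)$.
\end{lemm}

\begin{proof}
By the Milnor conjecture \cite{Voe2}, there is an exact sequence
$$0\rightarrow H^{n+1,n}(W)\stackrel{\tau}{\rightarrow}H^{n+1,n+1}(W)\rightarrow H^{n+1}(F(W)),$$
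and $\tau$ is also injective on $H^{n+1,n}(W\times\XX)$ (see \cite[Section 2]{OVV}). So $(v)\cup a=\tau\gamma'$ for some $\gamma'\in H^{n+1,n}(W)$, and $\gamma'=(v)\gamma$ on $W\times\XX$. By (\ref{eqQmu}), $(v)\mu^2$ is the pull-back of
$$Q_{n-1}\cdots Q_0\gamma'\in H^{4b+3,2b+1}(W).$$
This group is zero because $W$ is smooth and $4b+3>2(2b+1)$.
\end{proof}

Let now $\varphi$ be a nondegenerate quadratic form of rank $\ell\geq1$ over $F\supset K$. The form $\pi\otimes\varphi$ has dimension $2s$, with $s=\ell(b+1)$. Let $C\subset\A^{2s}\setminus\{0\}$ be the smooth variety of its nonzero isotropic vectors.

\begin{lemm}\label{lecone}
There are long exact sequences
$$H^{i,j}(\XX_F)\rightarrow H^{i,j}(C\times\XX)\rightarrow G^{i,j}\rightarrow H^{i+1,j}(\XX_F)\rightarrow H^{i+1,j}(C\times\XX),$$
where $G^{i,j}$ has a three step filtration whose graded pieces are subquotients of
$$H^{i-2s+2,\,j-s+1}(\XX_F),\qquad H^{i-2s+1,\,j-s}(\XX_F),\qquad H^{i-4s+3,\,j-2s+1}(\XX_F).$$
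\end{lemm}

\begin{proof}
Suppose first that the form is hyperbolic, so that $C=\{(x,y)\neq0,\ x\cdot y=0\}$. The open set $x\neq0$ is a vector bundle over $\A^s\setminus\{0\}$. Its complement is a copy of $\A^s\setminus\{0\}$, of codimension $s-1$. The Gysin triangle splits, as $H^{2,1}(F)=0$, and gives
\begin{equation}\label{eqsplit}
M(C)=\Z/2\oplus\Z/2(s-1)[2s-2]\oplus\Z/2(s)[2s-1]\oplus\Z/2(2s-1)[4s-3].
\end{equation}

In general, let $\Theta$ be the smooth $F$-scheme of isometries between $\pi$ and the hyperbolic form. Its \v{C}ech simplicial scheme is equivalent to $\XX_F$, and (\ref{eqsplit}) holds after pull-back to $\Theta$. It follows that $M(C\times\XX)$ is a successive extension of the four corresponding twists of $M(\XX_F)$. This is a standard descent argument (cf. \cite{Voesimp}), which we recall.

Let $M\cong M\otimes M(\XX_F)$ be a motive whose pull-back to $\Theta$ is a finite sum of Tate motives of distinct weights, and let $\Z/2(j)[i]$ be the one of least weight. For $r\geq1$, the weight $j$ cohomology of $M\otimes M(\Theta^r)$ is $H^0(\Theta^r,\Z/2)$, placed in degree $i$. There is a unique class which is nonzero on every component, so it descends to a morphism $M\rightarrow M(\XX_F)(j)[i]$. We replace $M$ by the fibre of this morphism and repeat. We end with a motive which vanishes on $\Theta$, hence is zero. For $M=M(C\times\XX)$ the first morphism is the projection to $M(\XX_F)$, and the lemma follows.
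\end{proof}

\begin{coro}\label{corocone}
(i) For $1\leq e\leq n-3$, we have $H^{4b+3+2e,\,2b+1+e}(\XX_F)=0$, and the pull-back
$$H^{4b+2+2e,\,2b+1+e}(\XX_F)\rightarrow H^{4b+2+2e,\,2b+1+e}(C\times\XX)$$
is surjective.

(ii) The kernel of $H^{4b+3,2b+1}(\XX_F)\rightarrow H^{4b+3,2b+1}(C\times\XX)$ is zero if $\ell\geq3$. It is generated by $(w)\mu^2$ if $\varphi=c\langle1,-w\rangle$.
\end{coro}

\begin{proof}
The first vanishing is (\ref{eqgap}) with $l=2$. For $0\leq e\leq n-3$, the groups of nonnegative weight which contribute to $G^{4b+2+2e,\,2b+1+e}$ have the following bidegrees:
$$\begin{array}{ll}
\ell=1:& (2b+2+2e,\,b+1+e),\quad (2b+1+2e,\,b+e),\quad (2e+1,\,e),\\
\ell=2:& (2e,\,e),\quad {\rm and}\ (2e-1,\,e-1)\ {\rm if}\ e\geq1,\\
\ell\geq3:& {\rm none}.
\end{array}$$
For $e\geq1$ they all vanish by (\ref{eqgap}), applied with $l=1$ for the first two and $l=0$ for the others. This proves (i).

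For $e=0$, we find that the kernel in (ii) is zero if $\ell\geq3$, and has order at most $2$ if $\ell=2$. In the second case $(w)\cup a$ vanishes over $F(C)$, so the kernel contains $(w)\mu^2$ by Lemma \ref{lesmooth}. We are done unless $(w)\mu^2=0$. But then $\pi\otimes\varphi$ is hyperbolic by (\ref{eqmu2}), so $C$ has a rational point and the kernel is zero.
\end{proof}

\section{Proof of Theorem \ref{theomain}}

\subsection{Zero-cycles and the norm group of a generic hypersurface}\label{secstep1}

Let $\mathcal{L}=\mathcal{A}^{\otimes2}$, where $\mathcal{A}$ is a very ample line bundle on $X$. Let $\mathbb{V}$ be the affine space $H^0(X,\mathcal{L})$, of dimension $r$, and let $F=k(\mathbb{V})$. Let $f\in H^0(X_F,\mathcal{L})$ be the generic section and let $D\subset X_F$ be its zero locus. By Bertini's theorem, $D$ is smooth and geometrically connected.

As $\mathcal{L}$ is a square, $f$ defines a class $(f)\in H^1(F(X))$ which is unramified outside $D$. For a $0$-cycle $z=\sum n_xx$ on $X$ we put
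$$f(z):=\prod_x N_{F(x)/F}(f(x))^{n_x}\in F^*,$$
using trivializations of $\mathcal{A}$ at the points $x$. This is well defined modulo squares.

\begin{prop}\label{prostep1}
If $f(z)\in N(D)$, then $z\in2\CH_0(X)+{\rm Im}\,\rho$.
\end{prop}

\begin{proof}
The universal hypersurface $\mathcal{D}\subset X\times\mathbb{V}$ is a vector bundle of rank $r-1$ over $X$. Let
$$c:\CH_{r-1}(\mathcal{D})\rightarrow\CH_0(X)$$
be the inverse of the pull-back, and let $q:\mathcal{D}\rightarrow\mathbb{V}$ be the second projection, which is proper. The pull-back $\mathcal{D}_z$ of $z$ satisfies $q_*\mathcal{D}_z={\rm div}\,f(z)$.

By assumption, $f(z)$ is a square times a product of norms of rational functions $\eta_j$ on $r$-dimensional subvarieties of $\mathcal{D}$ which dominate $\mathbb{V}$. The cycle $\epsilon=\mathcal{D}_z-\sum_j{\rm div}\,\eta_j$ thus satisfies $c(\epsilon)=z$, and the cycle $q_*\epsilon$ has even coefficients. It remains to prove the following.

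\begin{claim}
If $\epsilon$ is an $(r-1)$-cycle on $\mathcal{D}$ and $q_*\epsilon$ has even coefficients, then $c(\epsilon)\in2\CH_0(X)+{\rm Im}\,\rho$.
\end{claim}

Consider first a component $\Sigma$ of $\epsilon$ with ${\rm dim}\,q(\Sigma)<r-1$. Let $\overline{\Sigma}$ be its closure in $\PP(\mathcal{D}\oplus1)\subset X\times\PP(\mathbb{V}\oplus k)$, and let $\zeta$ be the hyperplane class. By \cite[Proposition 3.3]{Fulton}, $c(\Sigma)$ is the image in $X$ of $c_{r-1}(\mathcal{Q})\cap\overline{\Sigma}$, where $\mathcal{Q}$ is the universal quotient bundle. The total Chern class of $\mathcal{Q}$ is $(1+c_1(\mathcal{L}))^{-1}(1-\zeta)^{-1}$, so $c_{r-1}(\mathcal{Q})=\zeta^{r-1}$ modulo $2$. The image of $\overline{\Sigma}$ in $\PP(\mathbb{V}\oplus k)$ misses a general line. Hence $c(\Sigma)\in2\CH_0(X)$.

We may now assume that all components of $\epsilon$ dominate the same prime divisor $W\subset\mathbb{V}$. They form a $0$-cycle of even degree on the fibre $\mathcal{D}_\kappa$, where $\kappa=k(W)$. Modulo $2$, such a cycle is a sum of push-forwards of reduced length $2$ subschemes $\xi\subset\mathcal{D}_{\kappa'}$, for finite extensions $\kappa'/\kappa$.

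Indeed, pull-back and push-forward along an extension of odd degree do not change a cycle modulo $2$. So we may assume that all its points are defined over a Galois extension whose degree is a power of $2$. The rational points of odd multiplicity are then even in number, and we group them in pairs. The residue field of any other point is a quadratic extension of a subfield $\kappa'$.

It thus suffices to treat the case where $\epsilon$ comes from one such $\xi$. Consider
$$\mathcal{D}^{[2]}=\{(\xi,g),\ g_{\mid\xi}=0\}\subset X^{[2]}\times\mathbb{V},$$
which is a vector bundle of rank $r-2$ over $X^{[2]}$. The push-forward of the point ${\rm Spec}\,\kappa'\rightarrow\mathcal{D}^{[2]}$ given by $\xi$ defines an $(r-1)$-cycle $\omega$ on $\mathcal{D}^{[2]}$. It is rationally equivalent to the pull-back of some $\Gamma\in\CH_1(X^{[2]})$.

The universal subscheme $\nu:\widetilde{X}\rightarrow X^{[2]}$ is the blow-up of the diagonal in $X\times X$. Denote its projections to $X$ by $p_1,\,p_2$, and its exceptional divisor by $\widetilde{E}$. There is an exact sequence
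$$0\rightarrow\nu^*\mathcal{D}^{[2]}\rightarrow p_1^*\mathcal{D}\rightarrow p_2^*\mathcal{L}(-\widetilde{E})\rightarrow0.$$
The cycle $\epsilon$ is obtained by pulling $\omega$ back to $\nu^*\mathcal{D}^{[2]}$ and pushing it forward to $p_1^*\mathcal{D}$, then to $\mathcal{D}$. Therefore
$$c(\epsilon)=p_{1*}\big((p_2^*c_1(\mathcal{L})-\widetilde{E})\cdot\nu^*\Gamma\big).$$
As $\nu$ maps $\widetilde{E}$ isomorphically onto $E$, this is equal to $\rho(\Gamma)$ modulo $2$.
\end{proof}

\subsection{Proof of Theorem \ref{theonorm}}\label{secstep2}

Let $D$ and $u$ be as in the theorem. We take $V$ and $\Lambda$ as in Section \ref{secforms} and put $h={\rm dim}\,\Lambda$. We choose $n\geq h+2$ and use the notation of Section \ref{secpfister}. From now on we work over $K$.

Let $\A$ be the affine space $V\otimes K^{2^n}$, of dimension $N>h$. A point $G$ of $\A$ is a $2^n$-tuple of forms of degree $d$ on $D$, so that $\pi(G)\in S_{2d}/I_{2d}$. Let $\PP=\PP^{h-1}$ be the space of lines in $\Lambda_K$, and put
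$$\mathcal{Z}=\{G,\ \pi(G)=0\}\subset\A,\qquad \mathcal{H}=\{(G,\lambda),\ \lambda(\pi(G))=0\}\subset\A\times\PP.$$
The projection $p:\mathcal{H}\rightarrow\PP$ is flat of relative dimension $N-1$. Its fibre over $\lambda$ is the cone of isotropic vectors of $\pi\otimes\varphi_\lambda$. We fix a rational point $\lambda_0\in\PP$.

\begin{lemm}\label{lefibre}
We have $p^*[\lambda_0]=\sum_jn_j[W_j]$ in $\CH_{N-1}(\mathcal{H})$, where the $W_j$ are subvarieties whose function fields $L_j$ satisfy $a_{L_j(D)}=0$.
\end{lemm}

\begin{proof}
Over $\A\setminus\mathcal{Z}$, the scheme $\mathcal{H}$ is the projectivization of the kernel of the surjection $\Lambda\otimes\mathcal{O}\rightarrow\mathcal{O}$ given by $\pi(G)$. This kernel has rank $h-1$ and trivial Chern classes, so the $(h-1)$-th power of the hyperplane class vanishes there. This power is the class of $p^*[\lambda_0]$, which is therefore rationally equivalent to a cycle supported on $\mathcal{Z}\times\PP$.

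A component $W_j$ of this cycle has dimension $N-1>h-1$, so it is not contained in $\{0\}\times\PP$. Its generic point gives a nonzero $G$ over $L_j$ with $\pi(G)=0$. As $D_{L_j}$ is integral, $\pi$ is isotropic over $L_j(D)$.
\end{proof}

We will show that one of the fields $L_j$ has the required property. So we assume that
\begin{equation}\label{eqassume}
(u)\cup a=0\ \ {\rm in}\ H^{n+1}(L_j)\ \ {\rm for\ all}\ j,
\end{equation}
and we prove that $u\in N(D)$.

We use motives with compact support \cite[Section 4]{Voetri}, with $\Z/2$-coefficients and with the Tate twist inverted. For a quasi-projective $K$-scheme $Y$, put
$$\mathbb{H}_{i,j}(Y):={\rm Hom}\,(M(\XX)(j)[i],\,M^c(Y)).$$
These groups have proper push-forwards, flat pull-backs, and localization sequences compatible with both. If $Y$ is smooth of pure dimension $e$, duality gives $\mathbb{H}_{i,j}(Y)=H^{2e-i,\,e-j}(Y\times\XX)$. For a locally closed subset $Y\subset\PP$, we write
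$$A_i(Y):=\mathbb{H}_{i-4b-3,\,-2b-1}(Y),\qquad B_i(Y):=\mathbb{H}_{i-4b-3+2(N-1),\,N-2b-2}(p^{-1}(Y)).$$
We have maps $p^*:A_i(Y)\rightarrow B_i(Y)$. If $Y$ is smooth of pure dimension $e$, then
$$A_i(Y)=H^{4b+3+2e-i,\,2b+1+e}(Y\times\XX).$$
If $Y$ is closed, push-forward to ${\rm Spec}\,K$ gives a map
$${\rm deg}:A_0(Y)\rightarrow H^{4b+3,2b+1}(\XX).$$

\begin{lemm}\label{lesupport}
There exist a finite set $Y$ of closed points of $\PP$ and a class $\beta\in A_0(Y)$ such that
\begin{equation}\label{eqbeta}
p^*\beta=0\ \ {\rm in}\ B_0(Y),\qquad{\rm deg}\,\beta=(u)\mu^2.
\end{equation}
\end{lemm}

\begin{proof}
We first observe that (\ref{eqbeta}) holds for $Y=\PP$ and $\beta=(u)\mu^2\cdot[\lambda_0]$. Indeed,
$$p^*\beta=\sum_jn_j\,(u)\mu^2\cdot[W_j]$$
by Lemma \ref{lefibre}. If $\widetilde{W}_j\rightarrow W_j$ is a desingularization, then $(u)\mu^2\cdot[W_j]$ is the push-forward of the class $(u)\mu^2\in H^{4b+3,2b+1}(\widetilde{W}_j\times\XX)$. This class is zero by (\ref{eqassume}) and Lemma \ref{lesmooth}.

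Suppose now that (\ref{eqbeta}) holds for a closed subset $Y$ of dimension $e\geq1$. Note that $e\leq h-1\leq n-3$. We show that $Y$ can be replaced by a closed subset of smaller dimension. Let $U\subset Y$ run through the smooth open subsets of pure dimension $e$ whose complement $Y'$ has dimension $<e$. We claim that
\begin{equation}\label{eqlimit}
\varinjlim_U A_0(U)=0,\qquad p^*:\varinjlim_U A_1(U)\rightarrow\varinjlim_U B_1(U)\ \ {\rm is\ surjective}.
\end{equation}

To see this, we may assume that $U$ is connected, with function field $F$. The groups $H^{i,j}(-\times\XX)$ commute with passage to the generic fibre, since only finitely many terms of $\XX$ contribute in each degree. The first statement thus follows from Corollary \ref{corocone} (i).

For the second, we shrink $U$ so that the forms $\varphi_\lambda$ are diagonalized over $U$, of constant rank $\ell$. Put $s=\ell(b+1)$. Up to a product with an affine space, $p^{-1}(U)$ is the union of a vertex isomorphic to $U$, of codimension $2s-1$, and of a smooth $U$-scheme whose generic fibre is the variety $C$ of Lemma \ref{lecone}. The contribution of the vertex to $\varinjlim B_1(U)$ is
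$$H^{4b+4+2e-4s,\ 2b+2+e-2s}(\XX_F).$$
For $\ell=1$ this is $H^{2e,e}(\XX_F)$, which vanishes by (\ref{eqgap}). For $\ell\geq2$ it has negative weight. Hence $\varinjlim B_1(U)$ injects into $H^{4b+2+2e,\,2b+1+e}(C\times\XX)$, and Corollary \ref{corocone} (i) gives (\ref{eqlimit}).

By the first part of (\ref{eqlimit}), we can choose $U$ so that $\beta$ comes from a class $\beta'\in A_0(Y')$. As $p^*\beta'$ vanishes in $B_0(Y)$, it is the boundary of some $\eta\in B_1(U)$. By the second part of (\ref{eqlimit}), after shrinking $U$ we have $\eta=p^*\eta'$ with $\eta'\in A_1(U)$. Then $\beta'-\partial\eta'\in A_0(Y')$ satisfies (\ref{eqbeta}). We conclude by induction on $e$.
\end{proof}

Let $Y$ and $\beta$ be as in Lemma \ref{lesupport}, and let $\lambda\in Y$ have residue field $F$. By (\ref{eqmu2}), the component of $\beta$ at $\lambda$ is $(v_\lambda)\mu^2$ for some $v_\lambda\in F^*$. Since $p^*\beta=0$, it vanishes on $C\times\XX$, where $C$ is attached to the nondegenerate part of $\varphi_\lambda$.

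We can choose $v_\lambda$ in $N(D_F)$. If $\varphi_\lambda$ has rank $1$, this is because $N(D_F)=F^*$ by Lemma \ref{lelowrank} (i). If it has rank at least $2$, this follows from Corollary \ref{corocone} (ii) and Lemma \ref{lelowrank} (ii). The projection formula now gives
$$(u)\mu^2={\rm deg}\,\beta=(v)\mu^2,\qquad v=\prod_{\lambda\in Y}N_{K(\lambda)/K}(v_\lambda)\in N(D_K).$$
By (\ref{eqmu2}), we get $(u)\cup a=(v)\cup a$ in $H^{n+1}(K)$.

We finally take successive residues along $t_n=0,\ldots,t_1=0$. The left hand side gives $(u)\in H^1(k)$. The right hand side is a sum of corestrictions from finite extensions of $K$ over which $D$ has a point. The residue of a corestriction is the sum of the corestrictions of the residues at the places above. As $D$ is proper and defined over $k$, it has a point over the residue field of each of these places. After $n$ steps, $(u)$ is therefore a sum of corestrictions from finite extensions of $k$ over which $D$ has a point. This says that $u\in N(D)$, and Theorem \ref{theonorm} is proved. \qed

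\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{theomain}]
Let $F$, $f$ and $D$ be as in Section \ref{secstep1}. By Proposition \ref{prostep1}, $f(z)\notin N(D)$. Theorem \ref{theonorm} gives a finitely generated extension $L/F$ and a symbol $a$ over $L$ such that $a_{L(D)}=0$ and $(f(z))\cup a\neq0$. Put
$$\alpha:=(f)\cup a\in H^*(L(X)).$$
This class is unramified outside $D_L$, and its residue along $D_L$ is $a_{L(D)}=0$. So $\alpha\in H^*_\nr(X_L)$. The support of $z$ does not meet $D_L$, and the projection formula gives $\alpha(z)=(f(z))\cup a\neq0$.
\end{proof}

\section{Complements and final comments}\label{seccomments}

The proof of Theorem \ref{theospec} follows the degeneration method in the form given by Schreieder \cite{Schr}. The additional term $\rho(\Gamma)$ is controlled by two of the relations found by Totaro.

\begin{theo} (Totaro, \cite[Theorem 2.1]{Tot}) \label{theototaro}
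Let $Y$ be a complex projective manifold of dimension at least $3$. The kernel of
$$i_*\circ p_E^*:H^*(Y,\Z/2)\rightarrow H^{*+2}(Y^{[2]},\Z/2)$$
contains $Sq^1x$ for every class $x$ of degree $2$. It contains $Sq^3x=x^2$ for every class $x$ of degree $3$ with $Sq^1x=0$.
\end{theo}

\begin{proof}[Proof of Theorem \ref{theospec}]
The very general fibre is abstractly isomorphic to the geometric generic fibre. Assume that the latter has universally trivial unramified cohomology, so that it satisfies (\ref{eqdiag}). Choose an arc ${\rm Spec}\,\C[[t]]\rightarrow B$ which is centered at the point under the given fibre and dominates $B$. After replacing $t$ by a root, (\ref{eqdiag}) holds over $\C((t))$.

Let $\mathcal{U}$ be the smooth locus of the family over $\C[[t]]$. Its special fibre is $U$. Specialization commutes with proper push-forward and with intersection with a relative Cartier divisor \cite[20.3]{Fulton}. Applying this to the relative Hilbert square of $\mathcal{U}$, we get a relation of the form (\ref{eqdiag}) on $U\times U$, in which the term $U\times x$ may be absent. The localization sequence then gives
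$$\Delta_Y=Y\times z_0+Z+2Z'+\rho(\Gamma)+\sum_jZ_j\ \ {\rm in}\ \CH_m(Y\times Y).$$
Here $z_0$ is a $0$-cycle, no component of $Z$ dominates the first factor, $\Gamma\in\CH_{m+1}(Y\times Y^{[2]})$, and $Z_j$ is supported on $Y\times Y_j$.

Put $w=\overline{\sigma}$ in case (a) and $w=\overline{\sigma}^2$ in case (b). We pull $w$ back from the second factor by each of these correspondences. The terms $Y\times z_0$, $2Z'$ and $Z_j$ give $0$. In case (a), $\sigma$ is an integral Bockstein, so $w$ is in the image of $Sq^1$. In both cases Theorem \ref{theototaro} thus gives
$$\rho(\Gamma)^*w=\Gamma^*(i_*p_E^*w)=0.$$

It remains to treat a component $Z_0$ of $Z$. It lifts to a cycle $\widetilde{Z}_0$ on $\widetilde{D}\times Y$, where $\iota:\widetilde{D}\rightarrow Y$ is a desingularization of its first projection, of codimension $c\geq1$. Then $Z_0^*\sigma=\iota_*\eta$, with $\eta=\widetilde{Z}_0^*\sigma\in H^{3-2c}(\widetilde{D},\Z)$. This group is torsion free, so $Z_0^*w=0$ in case (a).

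In case (b) we argue as in \cite{BeOt}. The operation $Q_1=Sq^3+Sq^2Sq^1$ commutes with algebraic correspondences and kills reductions of integral classes of degree $1$. As $w=Q_1\overline{\sigma}$, we get $Z_0^*w=\iota_*Q_1\overline{\eta}=0$.

We conclude that $w=\Delta_Y^*w=0$, a contradiction.
\end{proof}

Universal triviality can be expressed in terms of complex projective manifolds only.

\begin{lemm}\label{leproduct}
If the unramified cohomology of a complex projective manifold $X$ is not universally trivial, there is a smooth projective variety $T$ such that $H^*_\nr(T)\rightarrow H^*_\nr(X\times T)$ is not surjective.
\end{lemm}

\begin{proof}
Fix $x\in X(\C)$. Choose a smooth projective $T$ and a nonzero class $\alpha\in H^n_\nr(X_{\C(T)})$ with $\alpha(x)=0$, in such a way that $n$ is minimal. For a prime divisor $T'\subset T$, the residue of $\alpha$ along $X\times T'$ lies in $H^{n-1}_\nr(X_{\C(T')})$ and vanishes at $x$. It is thus zero. So $\alpha\in H^n_\nr(X\times T)$, and $\alpha$ does not come from $T$.
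\end{proof}

\begin{proof}[Proof of Corollary \ref{coroex}]
We use the hypersurface of Hassett, Pirutka and Tschinkel \cite{HPT},
\begin{equation}\label{eqhpt}
yz\,s^2+xz\,t^2+xy\,u^2+(x^2+y^2+z^2-2xy-2yz-2xz)\,v^2=0\ \ {\rm in}\ \PP^2\times\PP^3,
\end{equation}
and the quartic in $\PP^5$ obtained by setting $v=z$. Both are integral, and they are birational to the same quadric surface bundle over $\PP^2$. In each case we choose a compactification $Y$ of the smooth locus, as in Theorem \ref{theospec}, which maps to $\PP^2$ with generic fibre the smooth quadric (\ref{eqhpt}).

By \cite{HPT}, the quaternion algebra $(x/z,y/z)$ defines a nonzero element of ${\rm Br}(Y)$. The quadric has a point over the rational field $\C(\sqrt{x/y},\,y/z)$, so $Y$ has a unirational parametrization of degree $2$. Hence ${\rm Br}(Y)={\rm Tors}\,H^3(Y,\Z)$, and this group is killed by $2$. The resulting class $\sigma$ therefore satisfies $2\sigma=0$ and $\overline{\sigma}\neq0$.

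By \cite[Theorem 9.2]{Schr}, the Brauer class vanishes on every divisor $Y_j$ which does not dominate $\PP^2$. A dominant $Y_j$ occurs only for the quartic. Its generic fibre is the conic $yz\,s^2+xz\,t^2+xy\,u^2=0$, which splits $(x/z,y/z)$. So $\sigma$ vanishes on every $Y_j$, and we conclude by Theorem \ref{theospec} (a) and Lemma \ref{leproduct}.
\end{proof}

We end with the questions left open by our argument.

\begin{question}\label{qrho}
Does (\ref{eqdiag}) imply the same relation with $\Gamma=0$? Alternatively, can every class of ${\rm Im}\,\rho$ which is not divisible by $2$ be detected by the pairing (\ref{eqpairing})?
\end{question}

A positive answer to either form would show that a rationally connected manifold with universally trivial mod $2$ unramified cohomology has a decomposition of an odd multiple of its diagonal.

\begin{question}
Does Theorem \ref{theonorm} hold modulo an odd prime?
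\end{question}

Our proof uses the prime $2$ through the fact that a symbol has a generic splitting variety given by one quadratic equation. This is what makes the fibres of $\mathcal{H}\rightarrow\PP$ computable. Finally, the classes we construct have large degree, and it would be interesting to know the least degree which occurs for the fourfolds of Corollary \ref{coroex}.

\begin{thebibliography}{99}
\bibitem{ACP} A. Auel, J.-L. Colliot-Th\'el\`ene, R. Parimala. Universal unramified cohomology of cubic fourfolds containing a plane, in {\it Brauer groups and obstruction problems}, Progr. Math. 320, Birkh\"auser (2017).
\bibitem{BeOt} O. Benoist, J. C. Ottem. Two coniveau filtrations, Duke Math. J. 170 (2021).
\bibitem{BH} W. Bruns, J. Herzog. {\it Cohen--Macaulay rings}, revised edition, Cambridge University Press (1998).
\bibitem{CTP} J.-L. Colliot-Th\'el\`ene, A. Pirutka. Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
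\bibitem{Fulton} W. Fulton. {\it Intersection theory}, second edition, Springer (1998).
\bibitem{HPT} B. Hassett, A. Pirutka, Yu. Tschinkel. Stable rationality of quadric surface bundles over surfaces, Acta Math. 220 (2018).
\bibitem{Hoff} D. Hoffmann. Isotropy of quadratic forms over the function field of a quadric, Math. Z. 220 (1995).
\bibitem{Kahn} B. Kahn. Torsion order of smooth projective surfaces, Comment. Math. Helv. 92 (2017).
\bibitem{Merk} A. Merkurjev. Unramified elements in cycle modules, J. London Math. Soc. 78 (2008).
\bibitem{OVV} D. Orlov, A. Vishik, V. Voevodsky. An exact sequence for $K^M_*/2$ with applications to quadratic forms, Ann. of Math. 165 (2007).
\bibitem{OtRe} J. C. Ottem, J. V. Rennemo. Fano varieties with torsion in the third cohomology group, J. Reine Angew. Math. 814 (2024).
\bibitem{Schr} S. Schreieder. Stably irrational hypersurfaces of small slopes, J. Amer. Math. Soc. 32 (2019).
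\bibitem{Tian} Z. Tian. Local-global principle and integral Tate conjecture for certain varieties, arXiv:2211.15915.
\bibitem{Tot} B. Totaro. The integral cohomology of the Hilbert scheme of two points, Forum Math. Sigma 4 (2016), arXiv:1506.00968.
\bibitem{Vishik} A. Vishik. Isotropic motives, J. Inst. Math. Jussieu 21 (2022).
\bibitem{Voetri} V. Voevodsky. Triangulated categories of motives over a field, in {\it Cycles, transfers, and motivic homology theories}, Ann. of Math. Studies 143 (2000).
\bibitem{Voe2} V. Voevodsky. Motivic cohomology with $\Z/2$-coefficients, Publ. Math. IH\'ES 98 (2003).
\bibitem{Voesimp} V. Voevodsky. Motives over simplicial schemes, J. K-Theory 5 (2010).
\bibitem{Vinvent} C. Voisin. Unirational threefolds with no universal codimension 2 cycle, Invent. Math. 201 (2015).
\bibitem{Vconiveau} C. Voisin. On the coniveau of rationally connected threefolds, Geom. Topol. 26 (2022).
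\bibitem{Yag} N. Yagita. Applications of Atiyah--Hirzebruch spectral sequences for motivic cobordism, Proc. London Math. Soc. 90 (2005).
\end{thebibliography}
\end{document}
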